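# Travelling waves and the diameter of diffeomorphism groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bauer and Maor asked when the group $\mathrm{Diff}_0(M)$ of a closed manifold has finite diameter in the right-invariant $W^{s,p}$ metric. We answer this for all $s\ge0$, all $1<p<\infty$ and all $M$, apart from one range of exponents on 3-manifolds with finite nontrivial fundamental group. The proof combines the travelling waves of Bauer, Bruveris, Harms and Michor with a uniform version of their simplicity argument. Along the way we show that $\mathrm{Diff}_0(M)$ is bounded and uniformly perfect for every closed 4-manifold. We also show that $\mathrm{Homeo}_0(M)$ is coarsely bounded for smooth $M$ of dimension at least 5 with finite fundamental group.

## 1. Introduction

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$, and let $G=\mathrm{Diff}_0(M)$. For $s\ge0$ and $1<p<\infty$, let $\|\cdot\|$ be the Sobolev–Slobodeckij $W^{s,p}$ norm on vector fields. Set
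$$\ell_{s,p}(f)=\inf\int_0^1\|u_t\|\,dt,$$
where the infimum is over smooth time-dependent vector fields with time-one map $f$. The geodesic distance of the right-invariant metric is $\ell_{s,p}(fg^{-1})$, so the diameter of $G$ is $\sup_G\ell_{s,p}$.

### Previous results

Bauer, Bruveris, Harms and Michor [BBHM] studied when this distance vanishes. By the work of Jerrard and Maor [JM], it vanishes exactly when $sp\le n$ and $s<1$.

Bauer and Maor [BM] asked when the diameter is finite. They proved that it is infinite for $s\ge1+n/p$. They also proved that it is finite for $s<1+1/p$ on spheres, and more generally under a uniform fragmentation hypothesis on $M$. They conjectured that for spheres it is finite for all $s<1+n/p$, and asked what happens for other manifolds [BM, §1.4].

### New results

**Theorem A.** *Let $0\le s<1+n/p$.*

1. *If $sp\le n$, the diameter is finite for every $M$.*
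2. *Suppose $sp>n$.*
   - *For $n\ge4$, the diameter is finite if and only if $\pi_1(M)$ is finite.*
   - *For $n=2$, it is finite if and only if $M=S^2$.*
   - *For $n=3$, it is finite if $M=S^3$ and infinite if $\pi_1(M)$ is infinite.*

This proves the conjecture for spheres. It also shows that the $H^1$ metric has finite diameter on every $M$. For $n\ge4$, the $H^s$ diameter is finite exactly when $s\le n/2$ if $\pi_1(M)$ is infinite, and exactly when $s<n/2+1$ if $\pi_1(M)$ is finite.

**One case is not decided here:** $n=3$, $\pi_1(M)$ finite and nontrivial, and $3/p<s<1+3/p$.

The proof needs an answer to a problem of Burago, Ivanov and Polterovich [BIP]: is every conjugation-invariant norm on $G$ bounded? They proved this for spheres and 3-manifolds. Tsuboi [Ts] proved it for all $n\ne2,4$, and for even-dimensional manifolds without handles of middle index. It fails for surfaces other than $S^2$; see [BHW] and [Bö]. To my knowledge, general 4-manifolds have remained open.

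**Theorem B.** *If $n\ge3$, and in particular if $n=4$, every conjugation-invariant norm on $G$ is bounded. Every element of $G$ is a product of at most 16 commutators.*

Finally, $\mathrm{Homeo}_0(M)$ is *coarsely bounded* if it equals a finite power of each identity neighbourhood. By Mann and Rosendal [MR], this is equivalent to boundedness of the fragmentation metric of a fixed finite cover by balls. It holds for spheres and fails when $\pi_1(M)$ is infinite; see [MR]. Rosendal [R, §8] describes the case of other manifolds with finite fundamental group as completely open.

**Theorem C.** *If $M$ is smooth, $n\ge5$ and $\pi_1(M)$ is finite, then $\mathrm{Homeo}_0(M)$ is coarsely bounded.*

### Method and credits

In [BBHM], a travelling bump of height one and tiny norm produces one element of zero length. Simplicity of $G$ then spreads this property to the whole group.

For $s\ge1$ only the identity has zero length, but the same wave still shrinks any arc at almost no cost if $sp\le n$. We use this to bound the length uniformly on one conjugacy class. Theorem B then spreads the bound to the whole group.

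Several other ideas are borrowed. Cutting a shear into thin tubes and squeezing them comes from [JM]. Lemma 1 refines a rescaling argument of [BM]. Lemma 6 is a version of a decomposition in [BIP] and [Ts]. Placing all finger moves before all Whitney moves is a device from pseudo-isotopy theory [Q, §4]. Homotopies of bounded width appear in [CS].

## 2. Conventions and quoted results

For open $W\subset M$, let $G_W$ be the group of time-one maps of time-dependent fields supported in a compact subset of $W$. Then $gG_Wg^{-1}=G_{gW}$. If two such flows $f_t,g_t$ agree on a neighbourhood of a closed subset $P$ of $W$, then $g_1^{-1}f_1\in G_{W\setminus P}$.

A *length function* is a map $\ell:G\to[0,\infty)$ with $\ell(\mathrm{id})=0$, $\ell(f^{-1})=\ell(f)$ and $\ell(fg)\le\ell(f)+\ell(g)$. It need not be conjugation-invariant. An example is $\ell_{s,p}$. We call $\ell$ *locally bounded* if each point has a neighbourhood $W$ such that $\ell$ is bounded on $G_W$.

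An *arc system* is a finite disjoint union of smoothly embedded compact arcs.

Besides standard transversality, isotopy extension and Morse theory, we use the following results.

**(Q1)** [Th] If $W$ is connected, then $G_W$ is simple.

**(Q2)** [BIP, Theorems 1.11, 1.17, 1.18] Suppose a connected open manifold $X$ has an exhausting Morse function with finitely many critical points, all of index less than $\frac12\dim X$. Then every conjugation-invariant length function on $G_X$ is bounded, and each element of $G_X$ is a product of two commutators. The boundedness statement also holds for $\mathrm{Diff}_0(S^2)$.

**(Q3)** [EK] Given an open cover $W_1,\dots,W_J$ of $M$, every homeomorphism close enough to the identity is a product $g_1\cdots g_J$ with $\operatorname{supp}g_i\subset W_i$.

**(Q4)** [Mu], [Mü] For $n=2$ or $n\ge5$, every compactly supported homeomorphism of $\mathbb R^n$ is a uniform limit of compactly supported diffeomorphisms.

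**(Q5)** [Bö, Theorem 1.1] $\mathrm{Homeo}_0(\mathbb{RP}^2)$ has a nonzero homogeneous quasimorphism. Hence its commutator length is unbounded.

### Shears

Fix nonzero, nonnegative functions $\beta\in C_c^\infty((-1,1))$ and $\chi\in C_c^\infty((-1,1)^{n-1})$, with $\beta$ even. A *box* is a smooth embedding $\Phi:[-2,2]\times[-2,2]^{n-1}\to M$, with coordinates $(x,y)$. Its *lines* are the arcs $L_y=\Phi([-1,1]\times\{y\})$. Its *shear* is the time-one map of
$$\beta(x)\chi(y)\,\partial_x .$$
If $\chi=\sum\chi_j$, the shear is the commuting product of the time-one maps of the fields $\beta\chi_j\partial_x$.

The shears with boxes in $W$ are closed under conjugation by $G_W$, and under inversion (reflect $x$). By (Q1) they generate $G_W$ when $W$ is connected. Let $\nu(f)$ be the least number of shears with product $f$. This is a conjugation-invariant length function on $G$.

## 3. Two Sobolev estimates

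Put $\theta=1-s+n/p$.

**Lemma 1.** *Suppose $\theta>0$. There is $\Lambda$ such that, for all small $r$ and all $x\in M$, each $g\in G_{B(x,r)}$ is the time-one map of a field $u_t$ supported in $B(x,\Lambda r)$ with $\sup_t\|u_t\|\le\Lambda r^\theta$. In particular, $\ell_{s,p}$ is locally bounded.*

*Proof.* Work first in $\mathbb R^n$. For $0<\lambda\le1$, the field $u^\lambda(x)=\lambda u(x/\lambda)$ satisfies $\|u^\lambda\|\le\lambda^\theta\|u\|$.

Fix a field $\xi$ compactly supported in $B(0,2)$ and equal to $-x$ on $B(0,1)$. Let $c_t$ be the flow of the time-dependent field $\xi^{e^{-t}}$. Then $c_t(x)=e^{-t}x$ on $B(0,1)$, and the whole path $(c_t)_{t\ge0}$ has length at most $\|\xi\|/\theta$.

Let $g$ be generated by a field supported in $B(0,1)$, along a path of length $L$. Then $c_Tgc_T^{-1}$ is generated by the rescaled field, along a path of length at most $e^{-\theta T}L$. Write
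$$g=c_T^{-1}(c_Tgc_T^{-1})c_T$$
and take $T$ large. This joins $g$ to the identity by a path supported in $B(0,2)$, of length at most $2\|\xi\|/\theta+1$. After reparametrising time, its speed is at most $2\|\xi\|/\theta+2$.

Rescale by $r$ and transfer the result to $M$ through a finite atlas. ∎

**Lemma 2 (travelling wave).** *Suppose $sp\le n$. Let $u_t$, $0\le t\le T$, be a smooth field with flow $f_t$. Let $z\in M$ and $\varepsilon>0$. There is a smooth family $\psi_t:M\to[0,1]$ such that*
$$\int_0^T\|\psi_tu_t\|\,dt<\varepsilon$$
*and the flow of $\psi_tu_t$ agrees with $f_t$ on a neighbourhood of $z$.*

*Proof.* Take $b\in C_c^\infty(\mathbb R^n,[0,1])$ equal to 1 near 0. Since $sp\le n$, the functions $b(2^j\cdot)$ are bounded in the reflexive space $W^{s,p}$. They tend to 0 in $L^p$, hence weakly in $W^{s,p}$. By Mazur's lemma, they have finite convex combinations $\psi$ with arbitrarily small norm and support. Each such $\psi$ equals 1 near 0. (Compare the dyadic sums in [BBHM, §3].)

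Let $\kappa_i$ be a finite atlas with partition of unity $\rho_i$. Put $z_t=f_t(z)$ and
$$\psi_t(x)=\sum_i\rho_i(z_t)\,\psi\big(\kappa_i(x)-\kappa_i(z_t)\big).$$
Then $\psi_t=1$ on a ball about $z_t$ whose radius is independent of $t$, so the two flows agree near $z$. Also $\|\psi_tu_t\|\le C\|\psi\|$, with $C$ independent of $\psi$ and $t$. ∎

**Lemma 3.** *Suppose $sp\le n$. Let $A$ be an arc system in an open set $W$, and let $\eta,\varepsilon>0$. There is $h\in G_W$ with $\ell_{s,p}(h)<\varepsilon$ such that every component of $h(A)$ has diameter less than $\eta$.*

*Proof.* Treat each arc in its own small neighbourhood. Choose a field tangent to the arc that vanishes at the terminal point and points towards it elsewhere on the arc. For large $T$, its flow carries the initial point $z$ so far that the remaining subarc has diameter less than $\eta$.

Apply Lemma 2 at $z$. The new field is still tangent to the arc. Its flow fixes the terminal point and moves $z$ as before, so it maps the arc onto the same subarc. ∎

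## 4. A uniform bound on shears

Call an open set *$\eta$-fine* if all its components have diameter less than $\eta$.

**Proposition 4.** *Let $\ell$ be a length function, $W\subset M$ an open set, and $\eta,a,b>0$. Assume:*

- *(i) $\ell\le a$ on $G_Z$ for every $\eta$-fine $Z\subset W$.*
- *(ii) For every arc system $A\subset W$ there is $h\in G_W$ with $\ell(h)\le b$ such that the components of $h(A)$ have diameter less than $\eta$.*

*Then $\ell(F)\le2^{n-1}(5a+2b)$ for every shear $F$ whose box lies in $W$.*

*Proof.* Let $\Phi$ be the box. Choose $r<1/2$ so that $\Phi$ maps cubes of side $2r$ to sets of diameter less than $\eta$.

Consider the cubes $r(j+(-1,1)^{n-1})$, $j\in\mathbb Z^{n-1}$, that meet $[-1,1]^{n-1}$. Sort them by $j$ modulo 2. Cubes in the same class are disjoint. A partition of unity writes $F$ as a product of $2^{n-1}$ maps $F'$, each generated by a field $\beta\chi'\partial_x$. Here $\chi'$ has compact support in the union $Q$ of the cubes of one class.

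Let $Y$ be the set of centres of these cubes, and let $A=\bigcup_{y\in Y}L_y$. Take $h$ from (ii). Choose a neighbourhood $N\subset W$ of $A$ such that $h(N)$ is $\eta$-fine.

Let $\xi$ be a compactly supported field on $Q$ whose flow contracts $\operatorname{supp}\chi'$ towards $Y$. Choose functions $\rho_0,\rho_1$ with $\rho_0+\rho_1=1$ on $[-1,1]$, each compactly supported in a union of disjoint open intervals of length $2r$ in $(-2,2)$. Let $c_i$ be the time-$T$ map of $\rho_i(x)\xi(y)$.

By (i), $\ell(c_i)\le a$ for every $T$. On $[-1,1]\times Q$, the map $c=c_0c_1$ fixes $x$ and applies the time-$T$ map of $\xi$ to $y$. So $cF'c^{-1}\in G_N$ for large $T$. By (i) again, $\ell(hcF'c^{-1}h^{-1})\le a$. Therefore $\ell(F')\le a+4a+2b$. ∎

If $\ell$ is locally bounded, then (i) holds for $W=M$ with some $\eta$ and $a$. Indeed, take a finite cover $W_1,\dots,W_J$ such that $\ell$ is bounded on each $G_{W_i}$, and let $\eta$ be a Lebesgue number. Sorting the components of an $\eta$-fine set $Z$ gives $G_Z\subset G_{W_1}\cdots G_{W_J}$. If (ii) also holds for this $\eta$, Proposition 4 gives
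$$\ell\le C\nu. \tag{1}$$

## 5. Proof of Theorem B

Let $n\ge3$ and $k=\lfloor(n-1)/2\rfloor\ge1$. Choose a Morse function $\mu$ with one local minimum and one local maximum, whose value at each critical point is its index.

Let $\mathrm{Asc}(c)$ be the set of points converging to the critical point $c$ under the downward gradient flow. Define $\mathrm{Des}(c)$ in the same way using the upward flow. These are embedded Euclidean spaces of dimensions $n-\operatorname{ind}c$ and $\operatorname{ind}c$. Put
$$K=\bigcup_{\operatorname{ind}c>k}\mathrm{Asc}(c),\qquad K'=\bigcup_{\operatorname{ind}c<n-k}\mathrm{Des}(c),\qquad U=M\setminus K,\qquad U'=M\setminus K'.$$

By a *$d$-complex* we mean a compact set partitioned into finitely many submanifolds (strata) of dimension at most $d$, with the $d$-dimensional strata open in the set. Both $K$ and $K'$ are $(n-k-1)$-complexes.

Define the conjugation-invariant symmetric sets
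$$\mathcal S=\bigcup_{g\in G}G_{gU},\qquad \mathcal S'=\bigcup_{g\in G}G_{gU'}.$$
The downward flow moves each compact subset of $U$ into $X=\{\mu<k+\frac12\}$. So each element of $\mathcal S$ is conjugate into $G_X$, and (Q2) applies to $X$. The same holds for $\mathcal S'$, using $n-\mu$. Theorem B therefore follows from this statement:
$$\text{every element of }G\text{ is a product of at most eight elements of }\mathcal S\cup\mathcal S'. \tag{2}$$

### 5.1. Fixing a low-dimensional complex

**Lemma 5.**

*(a) If $h\in\mathcal S$ and $A$ is an arc system, there is an open $N\supset A$ with $h\in G_N\subset\mathcal S$.*

*(b) If $N$ is a finite disjoint union of open sets diffeomorphic to $\mathbb R^n$, then $G_N\subset\mathcal S$.*

*Proof.* (a) Let $h$ be generated by a field supported in a compact set $C\subset gU$. Since $K$ has codimension at least 2, there is a small perturbation $g'$ of $g$ such that $g'K$ misses $A$ and still misses $C$. Take $N=g'U$.

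(b) A compact subset of $N$ can be contracted into any neighbourhood of a suitable finite set. That finite set can be moved into $U$. ∎

**Lemma 6.** *If $P$ is a $k$-complex, then $G=\mathcal S\,\mathcal S\,G_{M\setminus P}$.*

*Proof.* Write $f=F_J\cdots F_1$, where $F_i$ is the shear of a box $\Phi_i$. Put $P_i=F_i\cdots F_1(P)$. Consider the maps
$$T_i:\big(\Phi_i(x,y),x'\big)\mapsto\Phi_i(x',y),$$
defined for $x'\in(-2,2)$ and for points $\Phi_i(x,y)\in P_{i-1}$ in the interior of the box.

Choose $g\in G$ so that $gK$ misses every $P_i$ and is transverse to every $T_i$, stratum by stratum. Since $(k+1)+(n-k-1)=n$, the closed set $T_i^{-1}(gK)$ involves only top strata and is discrete. Hence only finitely many lines $L_y$ of $\Phi_i$, with $y\in[-1,1]^{n-1}$, meet both $P_{i-1}$ and $gK$. Let $A_i$ be their union.

Choose a cutoff $\rho(y)$ equal to 1 near these finitely many values of $y$. The splitting $\chi=\rho\chi+(1-\rho)\chi$ gives $F_i=a_it_i$. By shrinking the support of $\rho$, we can arrange $a_i\in G_N$ for any prescribed neighbourhood $N$ of $A_i$.

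The flow defining $t_i$ moves points of $P_{i-1}$ only along lines that miss $gK$. So the trace of $P_{i-1}$ is a compact subset of $gU$. Cutting off the field outside a neighbourhood of this trace gives
$$F_i=a_iq_ir_i,\qquad q_i\in G_{gU},\qquad r_i\in G_{M\setminus P_{i-1}}.$$
Since $a_iq_i(P_{i-1})=P_i$, moving the factors $r_i$ to the right gives
$$f\in a_Jq_J\cdots a_1q_1\,G_{M\setminus P}.$$

Now choose the cutoffs in the order $i=J,J-1,\dots,1$. Suppose that $a_Jq_J\cdots a_{i+1}q_{i+1}=hq$ with $h\in\mathcal S$ and $q\in G_{gU}$. Apply Lemma 5(a) to $h$ and $q(A_i)$, and choose $a_i$ so that $hqa_iq^{-1}\in\mathcal S$. Then
$$hq\,a_iq_i=(hqa_iq^{-1})(qq_i)\in\mathcal S\,G_{gU}.$$
This completes the induction. ∎

If $n$ is odd, $K'$ is a $k$-complex, and Lemma 6 with $P=K'$ proves (2).

### 5.2. The middle dimension

Let $n=2m$, so that $m=k+1\ge2$. Put
$$P=\bigcup_{\operatorname{ind}c<m}\mathrm{Des}(c)\ \cup\bigcup_{\operatorname{ind}c>m}\mathrm{Asc}(c),\qquad V=M\setminus P.$$
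This $P$ is a $k$-complex. By Lemma 6, it suffices to write each element of $G_V$ as a product of six elements of $\mathcal S\cup\mathcal S'$.

The sets
$$D=K'\cap V=\bigcup_{\operatorname{ind}c=m}\mathrm{Des}(c),\qquad E=K\cap V=\bigcup_{\operatorname{ind}c=m}\mathrm{Asc}(c)$$
are properly embedded submanifolds of $V$. Each is a finite disjoint union of copies of $\mathbb R^m$. They meet transversally, at the critical points of index $m$. Fix tubular neighbourhoods $N_D,N_E\subset V$. By Lemma 5(b), $G_{N_D}$ and $G_{N_E}$ lie in $\mathcal S$.

Let $H_D\subset G_V$ be the subgroup of time-one maps of compactly supported time-dependent fields tangent to $D$. Define $H_E$ in the same way. A field tangent to $D$ can be cut off inside $N_D$ without changing its flow near $D$. Since $V\setminus D\subset U'$, this gives $H_D\subset G_{N_D}G_{U'}$. Taking inverses, and arguing similarly for $E$, we get
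$$H_D\subset G_{U'}\,G_{N_D},\qquad H_E\subset G_U\,G_{N_E}. \tag{3}$$

Let
$$\mathcal T=\{f\in G_V: f(D)\text{ is transverse to }E\}.$$
All paths below are smooth and supported in a compact subset of $V$. Write $[f]$ for the path component of $f$ in $\mathcal T$.

**Lemma 7.** *A path $f_t$ in $\mathcal T$ has the form $f_t=q_tf_0r_t$, where $q_t$ and $r_t$ are flows of compactly supported fields tangent to $E$ and $D$ respectively.*

*Proof.* Let $u_t$ be the velocity field of $f_t$. Split $u_t=v_t+w_t$, with $v_t$ tangent to $E$ and $w_t$ tangent to $f_t(D)$. This is possible locally in space and time. Near an intersection point, defining functions of the two submanifolds form coordinates, and we split $u_t$ in those coordinates. Elsewhere one summand can be taken to be zero. Patch with a partition of unity.

Let $q_t$ be the flow of $v_t$. The velocity field of $q_t^{-1}f_t$ is tangent to $q_t^{-1}f_t(D)$, so this submanifold is constant in $t$. Set $r_t=f_0^{-1}q_t^{-1}f_t$. ∎

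A *finger* on $f\in\mathcal T$ consists of an embedded arc $\alpha\subset V$ and a smooth family $\varphi_\varepsilon\in G_V$, $0<\varepsilon\le\varepsilon_0$, such that:

- $\alpha$ meets $f(D)\cup E$ in finitely many points and misses $f(D)\cap E$;
- $\varphi_\varepsilon f\in\mathcal T$ for all $\varepsilon$;
- for each neighbourhood $N$ of $\alpha$, we have $\varphi_\varepsilon\in G_N$ for all small $\varepsilon$.

We then write $[f]\to[\varphi_\varepsilon f]$. The target does not depend on $\varepsilon$.

An arrow can be realised by a finger on any representative of its source. Indeed, let $f_t=q_tfr_t$ be as in Lemma 7. Then $(q_1\alpha,\,q_1\varphi_\varepsilon q_1^{-1})$ is a finger on $f_1$. The path $q_t\varphi_\varepsilon fr_t$ in $\mathcal T$ shows that it has the same target.

**Lemma 8.** *Any two components of $\mathcal T$ are joined by a finite chain of arrows and reversed arrows.*

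*Proof.* Join representatives by a generic path $f_t$ in $G_V$. Then the map $(t,x)\mapsto f_t(x)$ on $[0,1]\times D$ is transverse to $E$. On the preimage of $E$, the function $t$ is Morse with distinct critical values. So $f_t\in\mathcal T$ except at finitely many times, and at each such time there is a single tangency.

Consider one such time, and call it $t=0$. The two tangent spaces meet in a line. So there are coordinates $(x,y,z,w)\in\mathbb R\times\mathbb R^{m-1}\times\mathbb R^{m-1}\times\mathbb R$ in which
$$E=\{y=0,\ w=0\},\qquad f_t(D)=\{z=\zeta_t(x,y),\ w=\omega_t(x,y)\}.$$
At the origin $\omega=\partial_x\omega=0$, while $\partial_x^2\omega\ne0$ and $\partial_t\omega\ne0$.

Replace $z$ by $z-\zeta_t(x,y)$ and $w$ by $w-\omega_t(x,y)+\omega_t(x,0)$. Apply the Morse lemma with parameter to $\omega_t(x,0)$. After possibly changing the sign of $w$, and reparametrising and possibly reversing time, we obtain
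$$E=\{y=0,\ w=0\},\qquad f_t(D)=\{z=0,\ w=x^2-t\}.$$
These coordinate changes depend on $t$ but preserve $E$. We absorb their time dependence by composing $f_t$ with an isotopy preserving $E$. This does not change the components before and after the tangency. After rescaling, the model holds on a neighbourhood of $[-1,1]^n$ for $|t|\le\tau$, where $0<\tau\le1/8$, and there are no other tangencies at these times.

Let $\gamma:\mathbb R\to[0,1]$ be smooth, even, supported in $(-1,1)$, equal to 1 on $[-\frac12,\frac12]$, and nonincreasing on $[0,\infty)$. For $\varepsilon\le1/4$, let $\varphi^a_\varepsilon$ be the time-$a$ map of
$$-\gamma\big(|(x,y,z)|/\varepsilon\big)\,\gamma(w)\,\partial_w .$$
For $|t|\le\tau$ and $0\le a\le2\tau$, in the chart we have
$$\varphi_\varepsilon^af_t(D)=\big\{z=0,\ w=x^2-t-a\gamma(|(x,y)|/\varepsilon)\big\}.$$
The only critical point of $x\mapsto x^2-t-a\gamma(x/\varepsilon)$ is $x=0$. Hence $\varphi^a_\varepsilon f_t\in\mathcal T$ whenever $t+a\ne0$.

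It follows that $\varphi_\varepsilon^{2\tau}$ is a finger on $f_{-\tau}$, whose arc is the segment $|w|\le1$ of the $w$-axis. The path $\varphi_\varepsilon^{\tau-t}f_t$, $|t|\le\tau$, lies in $\mathcal T$ and joins $\varphi_\varepsilon^{2\tau}f_{-\tau}$ to $f_\tau$. Thus $[f_{-\tau}]\to[f_\tau]$. ∎

**Lemma 9.** *If $[f]\to[g]$ and $[f]\to[g']$, there is $[e]$ with $[g]\to[e]$ and $[g']\to[e]$.*

*Proof.* Let $(\alpha,\varphi_\varepsilon)$ and $(\alpha',\varphi'_\varepsilon)$ be fingers on $f$ realising the arrows. Transporting the second finger by an isotopy that preserves $f(D)$ and $E$ does not change its target.

Use such an isotopy to slide the finite set $\alpha'\cap(f(D)\cup E)$ off $\alpha$. This is possible because the set misses $f(D)\cap E$. Now $\alpha\cap\alpha'$ is a compact subset of $V\setminus(f(D)\cup E)$. Since $n\ge4$, a perturbation supported in this open set makes the arcs disjoint.

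For small $\varepsilon$ the two fingers are supported in disjoint neighbourhoods of their arcs. Transversality is local, so each remains a finger after the other has been applied. Take $e=\varphi_\varepsilon\varphi'_\varepsilon f$. ∎

*End of the proof of (2).* Let $f\in G_V$. Since $f$ is the identity off a compact set, a small perturbation $b\in G_{N_D}$ gives $fb\in\mathcal T$.

Call $[e]$ a *descendant* of $[g]$ if it is reached from $[g]$ by finitely many forward arrows, possibly none. Filling in a rectangular grid with Lemma 9 shows that two descendants of one component have a common descendant. So having a common descendant is an equivalence relation. By Lemma 8, $[fb]$ and $[\mathrm{id}]$ have a common descendant.

Every descendant of $[g]$ has the form $[hg]$ with $h\in\mathcal S\cap G_V$. To see this, induct on the number of arrows, realising the next arrow by a finger $(\alpha,\varphi_\varepsilon)$ on $hg$. Lemma 5(a), applied to $h$ and $\alpha$, gives $\varphi_\varepsilon h\in\mathcal S$ for small $\varepsilon$.

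Thus $[hfb]=[h']$ for some $h,h'\in\mathcal S$. By Lemma 7, $hfb=qh'r$ with $q\in H_E$ and $r\in H_D$. Hence
$$f=h^{-1}\cdot q\cdot h'\cdot rb^{-1}.$$
By (3), $q\in\mathcal S\mathcal S$ and $rb^{-1}\in\mathcal S'\mathcal S$. This gives six factors, which proves (2) and Theorem B. ∎

## 6. Finite fundamental group

**Theorem 10.** *Suppose that $M$ is a sphere, or that $n\ge4$ and $\pi_1(M)$ is finite. Then every locally bounded length function $\ell$ on $G$ is bounded.*

*Proof.* The function $\nu$ is bounded, by Theorem B or, for $S^2$, by (Q2). By (1), it suffices to verify condition (ii) of Proposition 4 for $W=M$ and a given $\eta$.

*Spheres.* Fix a round open ball $W_0$ with $\ell$ bounded on $G_{W_0}$, and a smaller round closed ball $B\subset W_0$. Given an arc system $A$, some element of $G_{W_0}$ expands a small ball in $W_0\setminus A$ over $B$. It therefore moves $A$ off $B$. One fixed element of $G$ then maps $S^n\setminus B$ into a set of diameter less than $\eta$.

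*The case $n\ge4$ with $\pi_1(M)$ finite.* Take a finite cover $W_1,\dots,W_J$ with $\ell$ bounded on each $G_{W_i}$. Choose $\chi_i\in C_c^\infty(W_i,[0,1])$ with $\max_i\chi_i=1$ everywhere. Choose $\delta<\eta/2$ so that $2\delta$ is below the injectivity radius and the closed $2\delta$-neighbourhood of $\operatorname{supp}\chi_i$ lies in $W_i$. Let $d$ denote uniform distance between maps.

**Step 1.** *Let $A$ be an arc system, $e:A\to M$ an embedding, and $e':A\to M$ a continuous map with $d(e,e')<2\delta$. There is $h\in G_{W_J}\cdots G_{W_1}$ with $d(he,e')$ arbitrarily small.*

We may assume that $e'$ is smooth. Put $e_0=e$, and suppose that $e_{i-1}$ is an embedding with $d(e_{i-1},e')<2\delta$. Move $e_{i-1}(a)$ towards $e'(a)$ along the minimal geodesic, by the fraction $\chi_i(e'(a))$ of the distance. All moving points stay in a compact subset of $W_i$.

Since $n\ge4$, a generic one-parameter family of maps of a 1-manifold consists of embeddings. So a small perturbation near the moving part turns this homotopy into an isotopy starting at $e_{i-1}$. It extends to an ambient isotopy supported in $W_i$. We obtain $e_i=h_ie_{i-1}$ with $h_i\in G_{W_i}$ and
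$$\operatorname{dist}(e_i(a),e'(a))\le\big(1-\chi_i(e'(a))\big)\operatorname{dist}(e_{i-1}(a),e'(a))+\varepsilon,$$
where $\varepsilon$ is as small as we wish. For each $a$, one of the factors $1-\chi_i(e'(a))$ vanishes. Hence $d(e_J,e')\le J\varepsilon$.

**Step 2.** *There is $L$ such that every path $e:[0,1]\to M$ admits paths $e=e^0,e^1,\dots,e^L$ with $d(e^j,e^{j+1})<\delta$ and $e^L$ constant.*

Lift to the universal cover $\widetilde M$, which is compact, and choose a finite $\delta/10$-net there. Let $\Gamma$ be the finite graph joining net points at distance less than $\delta/2$. Map it to $\widetilde M$ by minimal geodesics, and call this map $\iota$.

By subdividing $[0,1]$, we see that each path in $\widetilde M$ is at distance less than $\delta$ from $\iota\circ\sigma$, for some path $\sigma$ in $\Gamma$. Since $\widetilde M$ is simply connected, $\iota$ is null-homotopic. Fix one null-homotopy, and sample it finely enough that consecutive maps are at distance less than $\delta$. Compose these maps with $\sigma$ and project to $M$. Their number does not depend on $e$.

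**Conclusion.** Apply Step 2 to each arc of $A$, and then apply Step 1 $L$ times. After the $j$-th application the embedding is within $\delta$ of $e^j$, hence within $2\delta$ of $e^{j+1}$. At the end each arc has diameter less than $2\delta<\eta$. The total cost is at most $L\sum_i\sup_{G_{W_i}}\ell$, which is independent of $A$. ∎

**Lemma 11.** *For $n=2$ or $n\ge5$, the group $G$ is dense in $\mathrm{Homeo}_0(M)$.*

*Proof.* By (Q3), it suffices to approximate homeomorphisms compactly supported in a coordinate ball. Parametrise the ball by a Lipschitz diffeomorphism from $\mathbb R^n$. By (Q4), it suffices to approximate a compactly supported diffeomorphism $g$ of $\mathbb R^n$.

Put $g_\lambda(x)=\lambda g(x/\lambda)$. Varying $\lambda$ gives a compactly supported isotopy from the identity to $gg_\lambda^{-1}$. Moreover, $gg_\lambda^{-1}\to g$ uniformly as $\lambda\to0$. ∎

*Proof of Theorem C.* Let $O$ be a symmetric identity neighbourhood in $\mathrm{Homeo}_0(M)$. The set $O\cap G$ generates $G$, and it contains $G_W$ for every $W$ of small diameter. So its word length is locally bounded. Theorem 10 gives $G\subset O^L$ for some $L$. By Lemma 11, $\mathrm{Homeo}_0(M)=OG=O^{L+1}$. ∎

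## 7. Proof of Theorem A

Write $\ell=\ell_{s,p}$. By Lemma 1 it is locally bounded.

### 7.1. The case $sp\le n$

Lemma 3 gives condition (ii) of Proposition 4 for every $W$, $\eta$ and $b$. So (1) holds. For $n\ge3$, Theorem B finishes the proof.

Let $n=2$. Here $\nu$ may be unbounded, so we use Proposition 4 a second time. Choose a piecewise smooth finite graph $\Gamma\subset M$ whose complement is an open disc. By (1) and (Q2), there is $C_1$ with $\ell\le C_1$ on $G_{M\setminus\Gamma}$.

Let $W_r$ be the open $r$-neighbourhood of $\Gamma$. We claim that, for small $r$,
$$\ell(F)\le Cr^{\theta-1/p}\qquad\text{for every shear }F\text{ with box in }W_r, \tag{4}$$
where $C$ does not depend on $r$.

Choose a maximal $r$-separated set $Y\subset\Gamma$, so that $|Y|\le C/r$. Each component of an $r$-fine set $Z\subset W_r$ lies in a ball $B(y,3r)$ with $y\in Y$. Thus each $g\in G_Z$ is a commuting product of elements $g_y\in G_{B(y,3r)}$.

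By volume comparison, each ball $B(y,3\Lambda r)$ meets boundedly many of the others. So $Y$ splits into a bounded number of classes, within each of which these balls are disjoint.

Fields with disjoint supports satisfy
$$\Big\|\sum_y u_y\Big\|^p\le C\sum_y\|u_y\|^p.$$
For the fractional seminorm, this holds because at most two summands contribute at any pair of points. Within each class, run the paths from Lemma 1 simultaneously. This gives
$$\ell(g)\le C|Y|^{1/p}r^\theta\le Cr^{\theta-1/p}.$$
So condition (i) holds on $W_r$ with $\eta=r$ and $a=Cr^{\theta-1/p}$. Condition (ii) holds with $b=a$. This proves (4).

Now let $f\in G$ and fix $z\in M\setminus\Gamma$. By Lemma 2, $f=gf'$ with $\ell(g)\le1$ and $f'\in G_{M\setminus\{z\}}$. Write $f'$ as a product of $J$ shears whose boxes miss $z$.

For each $r$, some $c\in G_{M\setminus\Gamma}$ moves all these boxes into $W_r$. To find it, take a small disc about $z$ that misses the boxes and expand it over the compact set $M\setminus W_r$. Applying (4) to the factors of $cf'c^{-1}$ gives
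$$\ell(f)\le1+2C_1+JCr^{\theta-1/p}.$$
Since $\theta\ge1>1/p$, letting $r\to0$ gives $\ell(f)\le1+2C_1$.

### 7.2. The case $sp>n$

Theorem 10 gives all the finiteness assertions. For the others we use the Sobolev inequality $\|u\|_\infty\le C\|u\|$.

*Infinite fundamental group.* We use displacement in the universal cover, as in [MR]. Fix $x,y\in\widetilde M$ with different projections to $M$. Lifting isotopies gives
$$\operatorname{dist}(\tilde fx,\tilde fy)\le\operatorname{dist}(x,y)+2C\ell(f).$$
This holds for every lift $\tilde f$ of $f$, because deck transformations are isometries.

Let $\gamma$ be a deck transformation. Since $n\ge2$, there is a path from $y$ to $\gamma y$ that avoids the orbit of $x$. Pushing a point along its projection gives $f\in G$ with a lift that fixes $x$ and sends $y$ to $\gamma y$. The distances $\operatorname{dist}(x,\gamma y)$ are unbounded, so $\ell$ is unbounded.

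*The projective plane.* This is the only remaining surface. Suppose that $\ell$ is bounded, and fix $\varepsilon>0$. Cutting paths into pieces writes every element of $G$ as a product of boundedly many maps within uniform distance $\varepsilon$ of the identity. By Lemma 11, the same holds in $\mathrm{Homeo}_0(\mathbb{RP}^2)$.

Take $\varepsilon$ small. By (Q3), every element is then a product of boundedly many homeomorphisms compactly supported in discs. Each such homeomorphism $g$ is a commutator, by Anderson's trick. Choose $\tau$ in the group so that the sets $\tau^j(\operatorname{supp}g)$, $j\ge0$, are disjoint and shrink to a point. Then $h=\prod_{j\ge0}\tau^jg\tau^{-j}$ satisfies $g=h\tau h^{-1}\tau^{-1}$. All of this can be done inside the disc, so $h$ and $\tau$ are isotopic to the identity.

Thus commutator length is bounded on $\mathrm{Homeo}_0(\mathbb{RP}^2)$, contradicting (Q5). This completes the proof of Theorem A. ∎
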